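# Abelian groups of finite dp-rank: approximate subgroups, valuations and orders

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that if $X$ is a definable subset of an abelian group of dp-rank $d<\omega$, then the $d$-fold sum of $X-X$ is an approximate subgroup. The proof applies to locally definable groups, and so proves the conjecture of Eleftheriou and Peterzil on generic sets in o-minimal structures. We deduce that every unstable dp-minimal abelian group defines a valuation or a local order. This proves the conjecture of Simon–Walsberg and Alouf on dp-minimal expansions of $(\mathbb Z,+)$, and the trichotomy for dp-minimal expansions of fields proposed by Simon and Walsberg. We also show that every dp-minimal expansion of $\mathbb Q_p$ is P-minimal.

## 1. Introduction

Simon and Walsberg [SW] described the definable sets in several classes of dp-minimal structures that carry an order, a cyclic order or a valuation. They asked, for the integers and for fields, whether instability forces such structure to be present. We prove a general result of this kind for abelian groups.

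Groups may carry arbitrary extra structure. Unless a particular model is named, we work in a monster model, and "definable" allows parameters. We write $kX$ for the $k$-fold sumset of $X$, and $k\cdot X$ for $\{kx:x\in X\}$. A *locally definable* group is a small union of definable sets, with group operations that are definable on definable subsets.

### New results

The first theorem is an analogue of Zilber's indecomposability theorem.

**Theorem A.** *Let $G$ be a locally definable abelian group whose definable subsets have dp-rank at most $d$, where $1\le d<\omega$. For every nonempty definable $X\subseteq G$ and every $n$, finitely many translates of $dX-dX$ cover $nX-nX$. In particular, $dX-dX$ is an approximate subgroup. For fixed $n$, the number of translates is bounded in definable families.*

Call a homomorphism $\pi$ from a subgroup $W\le G$ onto a locally compact group *proper* if, whenever $C$ is compact, $O$ is open and $C\subseteq O$, some definable set lies between $\pi^{-1}(C)$ and $\pi^{-1}(O)$. A *Euclidean section* of $G$ is a proper homomorphism onto $\mathbb R^n$ with $n\ge1$.

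**Theorem B.** *An unstable abelian group of finite dp-rank has a uniformly definable infinite chain of subgroups or a Euclidean section.*

A *definable valuation* on $G$ is an infinite definable family of subgroups that is linearly ordered by inclusion. A *local order* consists of subgroups $H\le W\le G$, with $H$ definable, and a group order on $W/H$ satisfying two conditions:

- every interval $[a,b]$ is a definable subset of $G/H$ on which the order is definable;
- some such interval is infinite.

**Theorem C.** *Every unstable dp-minimal abelian group has a definable valuation or a local order. In particular, it interprets an infinite linear order.*

For irrational $\alpha$, let $C_\alpha$ be the cyclic order induced on $\mathbb Z$ by $x\mapsto x\alpha\in\mathbb R/\mathbb Z$. A *generalized valuation* on $\mathbb Z$ is a map $v(x)=\sup\{i:x\in B_i\}$, where $\mathbb Z=B_0>B_1>\cdots$ are subgroups. It is called definable if the relation $v(x)\le v(y)$ is definable.

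**Theorem D.**

1. *A proper dp-minimal expansion of $(\mathbb Z,+)$ satisfies exactly one of the following: it is interdefinable with $(\mathbb Z,+,<)$; it defines some $C_\alpha$; it defines a generalized valuation.*
2. *A dp-minimal expansion of an infinite field is strongly minimal, or defines a field order, or defines a nontrivial field valuation.*
3. *Every dp-minimal expansion of a finite extension of $\mathbb Q_p$ is P-minimal.*

### Previous results

Eleftheriou and Peterzil [EP1] conjectured that definably generated abelian groups in o-minimal structures contain definable generic sets. Equivalently, some iterated sum of $X-X$ should always be an approximate subgroup [BEP, Conjecture 1.8]. This was proved for subgroups of $(R^n,+)$ over o-minimal fields [EP2], and for subgroups of semialgebraic groups when $X$ is semialgebraic or definable in a model of $\mathrm{Th}(\mathbb R_{\mathrm{an},\exp})$ [BEP]. Theorem A proves it in general, with $d$ the dimension of the group.

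Simon [S2] showed that every unstable NIP theory has an infinite $\bigvee$-definable linear quasi-order. This partially answers the question whether such theories interpret an infinite linear order. Theorem C answers that question for dp-minimal abelian groups.

Theorem D(1) is the conjecture of [SW, §6.3], in the precise form stated by Alouf [A2, Conjecture 1.1]. It also implies Walsberg's conjecture [W, Conjecture 1]. The cyclic and valued examples come from [TW, AE, Cl]. Conant and Pillay [CP] excluded stable proper expansions. Alouf characterized the first case [A1], and showed that the second occurs when $G^{00}\ne G^0$ [A2]. The remaining case was open.

Theorem D(2) answers the question in [SW, §5.7]. Johnson's classification [J2] had reduced it to expansions of algebraically closed fields. Theorem D(3) answers [SW, Question 1], where only definable subsets of the standard model were shown to be semialgebraic.

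## 2. Standard tools

Symmetric sets are assumed to contain $0$. We use the following facts; [S1] is a general reference.

**(F1)** If $z$ has dp-rank at most $d$ over $A$, then from any finite family of mutually $A$-indiscernible sequences one can remove at most $d$ so that the rest are mutually $Az$-indiscernible [KOU].

**(F2)** The following hold in an NIP theory.

- If $(X_i)$ is an indiscernible sequence of definable sets, then the sets $X_{2i}\triangle X_{2i+1}$ are $k$-inconsistent for some $k$.
- (Baldwin–Saxl.) Every finite intersection of subgroups from a definable family is an intersection of boundedly many of them.
- (VC theorem.) For each definable family and $\varepsilon>0$ there is $N$ such that the uniform measure on any nonempty finite set $\Phi$ is approximated within $\varepsilon$, on the whole family, by the average over some $N$-tuple from $\Phi$.

**(F3)** A dp-minimal structure has no two uniformly definable infinite sequences of unary sets, each $k$-inconsistent, such that every member of the first meets every member of the second.

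**(F4)** The group generated by a definable approximate subgroup of an abelian group has a type-definable subgroup of bounded index. The quotient is locally compact in the logic topology, and the quotient map is proper. This is [MW, Theorem 12] together with the amenability of abelian approximate subgroups; see [Kr].

**(F5)** If a group is covered by $r$ cosets of subgroups, then one of these subgroups has index at most $r$ [N].

## 3. Absorption and the proof of Theorem A

Let $G$ be as in Theorem A, defined without parameters.

Let $e$ be the largest number for which there are a definable $Y\subseteq G$, formulas $\varphi_1,\dots,\varphi_e$ and tuples $b_{s,i}$ ($s\le e$, $i<\omega$) such that, for every $\eta\in\omega^e$, some $a\in Y$ satisfies

$$\varphi_s(a,b_{s,i})\iff i<\eta(s)\qquad\text{for all }s,i.\tag{1}$$

This is the op-dimension of Guingona and Hill [GH]. Extracting mutually indiscernible rows shows that $e\le d$. If $G$ is the whole structure, then $e\ge1$ exactly when $G$ is unstable.

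**Lemma 3.1.** *Divide finitely many mutually $A$-indiscernible sequences into finitely many convex blocks of order type $\mathbb Q$. Suppose all the blocks are mutually indiscernible over $Az$, where $z\in G$. Call the gap between two consecutive blocks* visible *if their concatenation is not indiscernible over $Az$ together with the other blocks.*

1. *At each visible gap, some formula $\theta(z,y)$, with parameters from $A$ and the blocks, holds just to the left of the gap and fails just to the right.*
2. *At most $e$ gaps are visible.*
3. *Cutting only at the visible gaps gives mutually $Az$-indiscernible sequences.*

*Proof.* (1) Take a formula witnessing visibility. Its truth value on an increasing tuple from the two blocks depends only on how many entries lie in the left block. So moving some single entry across the gap changes the truth value. Fix the other entries as parameters, and negate if necessary.

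(2) Choose disjoint convex neighbourhoods of the visible gaps that avoid the parameters of all the formulas in (1). These neighbourhoods are mutually indiscernible over $A$ and those parameters, and $z$ cuts each of them. By mutual indiscernibility and compactness, conjugates of $z$ realize every choice of cuts. This gives a pattern (1) with one row for each visible gap.

(3) An increasing tuple in one of the resulting sequences can be moved into its first block, one invisible gap at a time. This does not change its type over $Az$ and the other sequences. ∎

Let $I=(a_i^1,\dots,a_i^k)_{i\in J}$ be a sequence of tuples from $G$, where $J$ has order type $\mathbb Q$ or $\mathbb R$. Let $\Gamma(I)$ be the subgroup generated by all the differences $a_j^l-a_i^l$.

Fix a small base $A$. Call $y\in G$ *neutral* if $I$ is indiscernible over $Ay$. Say that $y$ *absorbs $I$ over $A$* if $y$ and all the elements $y-a_i^l$ are neutral.

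**Lemma 3.2.**

1. *Let $y$ be neutral. Suppose that for each $l$ there are an open convex $J'\subseteq J$ and $j\in J'$ such that $I|J'$ is indiscernible over $A\cup\{y-a_j^l\}$. Then $y$ absorbs $I$.*
2. *If $y$ absorbs $I$, then so does each $y-a_i^l$.*
3. *If $y$ absorbs $I$, then $y+\gamma\equiv_A y$ for every $\gamma\in\Gamma(I)$.*

*Proof.* (1) Given $i\in J$, take an order isomorphism $J\to J'$ sending $i$ to $j$. Since $y$ is neutral, the induced map on $I$ is elementary over $Ay$. Hence $y-a_i^l$ is neutral.

(2) The element $y'=y-a_i^l$ is neutral. Take an open interval $J'$ not containing $i$, and take $j\in J'$. For every $l'$, the element $y-a_j^{l'}$ is neutral. So $I|J'$ is indiscernible over $A\cup\{y-a_j^{l'},a_i^l\}$, and hence over $A\cup\{y'-a_j^{l'}\}$. Now apply (1).

(3) Keep $y'=y-a_i^l$, and let $j$ be arbitrary. An order automorphism of $J$ sending $i$ to $j$ induces an automorphism of the monster over $Ay'$. It sends $y=y'+a_i^l$ to $y+a_j^l-a_i^l$, and it only reindexes $I$. So $y+a_j^l-a_i^l$ absorbs $I$ and has the same type as $y$ over $A$. Iterate. ∎

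In the next proposition, the number of summands does not depend on the length $k$ of the tuples.

**Proposition 3.3.** *Let $X\subseteq G$ be $A$-definable, and let $I$ be an $A$-indiscernible sequence in $X^k$ of order type $\mathbb Q$. Then some $y\in dX$ absorbs $I$ over $A$.*

*Proof.* Divide $I$ into $(2d+1)k+d$ blocks of order type $\mathbb Q$. From the $s$-th block choose one entry $a_{i_s}^{l(s)}$, where $l(s)\equiv s\pmod k$. Let $z$ be the sum of the chosen entries.

By (F1), discard exactly $d$ blocks so that the rest are mutually $Az$-indiscernible. The surviving blocks form at most $d+1$ runs of consecutive blocks. By Lemma 3.1, cutting these runs at the visible gaps gives at most $2d+1$ mutually $Az$-indiscernible runs. One of them, say $I'$, has at least $k$ blocks. Let $A'$ consist of $A$ and the other surviving blocks. Then $I'$ is indiscernible over $A'z$.

The $s$-th block is indiscernible over $A$ and all the other blocks. So if it lies in $I'$, it is indiscernible over $A'\cup\{z-a_{i_s}^{l(s)}\}$. Every value of $l(s)$ occurs in $I'$. By Lemma 3.2(1), $z$ absorbs $I'$ over $A'$.

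Absorption is preserved when we subtract the summands that lie in $A'$. By Lemma 3.2(2), it is also preserved when we subtract the summands that lie in $I'$. What remains is the sum of the $d$ entries from the discarded blocks. Thus an element of $dX$ absorbs $I'$ over $A$. Since $I'\equiv_A I$, the result follows. ∎

**Proof of Theorem A.** Let $X$ be $A$-definable. By Proposition 3.3 and Lemma 3.2(3), for every $A$-indiscernible sequence $I$ in a power of $X$, indexed by $\mathbb Q$, the set $dX$ contains a coset of $\Gamma(I)$. Hence

$$\Gamma(I)\subseteq dX-dX.$$

Suppose finitely many translates of $dX-dX$ do not cover $nX-nX$. Then there is an infinite sequence $c_i\in nX-nX$ with $c_j-c_i\notin dX-dX$ for $i<j$. Write each $c_i$ as a signed sum of a tuple in $X^{2n}$, and extract an $A$-indiscernible sequence $I$ of such tuples. Now $c_j-c_i\in\Gamma(I)$, a contradiction. Uniformity in families follows by saturation. ∎

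## 4. Proof of Theorem B

From now on $G$ is the whole structure, of dp-rank at most $d$.

If $\sigma:W\to\mathbb R^n\times\mathbb Z^k$ is proper, then saturation shows that every definable subset of $W$ has closed and bounded image.

**Lemma 4.1.** *For every symmetric definable $X\subseteq G$ there is a proper homomorphism $\sigma$ from $\langle X\rangle$ onto some $\mathbb R^n\times\mathbb Z^k$. If $n=0$, then $\ker\sigma$ is definable and finitely many of its cosets cover $X$. If $n>0$, then $\sigma$ restricts to a Euclidean section onto $\mathbb R^n$.*

*Proof.* By Theorem A, the approximate subgroup $2dX$ generates $\langle X\rangle$. The quotient in (F4) is a compactly generated locally compact abelian group, so it has the form $\mathbb R^n\times\mathbb Z^k\times C$ with $C$ compact. Factor out $C$. The remaining assertions follow from properness. ∎

The next lemma passes from abstract subgroups to definable sets. This use of the VC theorem is in the spirit of [HPP].

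**Lemma 4.2.** *Let $\Gamma\le G$ be a small subgroup, $\psi(x,y)$ a formula and $k\ge1$. Let $\Sigma$ be a small set of pairs $(g,b)$ such that $\psi(x,b)$ has constant truth value on $g+\Gamma$. Then there is a symmetric definable $U\supseteq\Gamma$ such that*

$$(g,b),(g',b)\in\Sigma\ \text{ and }\ g-g'\in kU\quad\Longrightarrow\quad\big(\psi(g,b)\leftrightarrow\psi(g',b)\big).$$

*Proof.* Put $\varepsilon=1/(4k)$. Take $N$ from the VC theorem for the family of sets $\{x:\psi(g+x,b)\}$. For $f\in G^N$, let $\nu_f(g,b)$ be the proportion of $i\le N$ for which $\psi(g+f_i,b)$ holds. We seek $f$ such that:

- $|\nu_f(g+\gamma,b)-\nu_f(g,b)|\le3\varepsilon$ for all $g,b$ and all $\gamma\in\Gamma$;
- for $(g,b)\in\Sigma$, the number $\nu_f(g,b)$ is the truth value, $0$ or $1$, of $\psi(g,b)$.

Given finitely many $\gamma$, choose a nonempty finite $\Phi\subseteq\Gamma$ with $|\Phi\triangle(\Phi+\gamma)|\le\varepsilon|\Phi|$ for each of them. This is possible because $\Gamma$ is abelian. An $\varepsilon$-approximation $f\in\Phi^N$ satisfies the first condition for these $\gamma$, and satisfies the second. By saturation, some $f$ satisfies all the conditions.

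Let $U$ be the set of $t$ such that $|\nu_f(g+t,b)-\nu_f(g,b)|\le3\varepsilon$ for all $g,b$. Translation by an element of $kU$ changes $\nu_f$ by at most $3/4$, which gives the conclusion. ∎

**Proof of Theorem B.** Here $e\ge1$. Take a pattern (1), and temporarily add a function symbol $f$ that sends $(b_{1,\eta(1)},\dots,b_{e,\eta(e)})$ to a realization of the path $\eta$. Extract rows $(b_{s,i})_{i\in\mathbb R}$ that are mutually indiscernible in the expanded language. Put $a_r=f(b_{1,r},\dots,b_{e,r})$, and return to the original language. The sequence $c_r=(a_r,b_{1,r},\dots,b_{e,r})$ is indiscernible, and $\varphi_s(a_r,b_{s,i})$ holds exactly when $i<r$.

*Step 1: a sum detects a cut.* Let $m=d+2$, choose irrationals $r_1<\dots<r_m$, and put $z=\sum_j a_{r_j}$. The $r_j$ divide the rows $(b_{s,i})_{i\in\mathbb Q}$ into blocks, with $me$ gaps in total. By construction, these blocks are mutually indiscernible over $a_{r_1},\dots,a_{r_m}$.

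We claim that some gap is visible for $z$. If not, the rows are mutually indiscernible over $z$. Apply Lemma 3.1 successively to $a_{r_1},\dots,a_{r_{m-1}}$, each time cutting at the visible gaps and adding the element to the base. At most $(m-1)e$ gaps are cut. The resulting sequences are indiscernible over all the $a_{r_j}$, since $a_{r_m}$ is definable from $z$ and the others. But each of the $me$ gaps is detected by some $\varphi_s(a_{r_j},y)$. This is a contradiction.

Let $\theta$ witness a visible gap, in row $s$ at $r\in\{r_1,\dots,r_m\}$. Put $w=z-a_r$. Choose an open interval $J'\ni r$ whose closure avoids the other $r_j$ and the indices of the parameters of $\theta$. By indiscernibility,

$$\theta(w+a_p,b_{s,i})\iff i<p\qquad\text{for distinct }i,p\in J'.\tag{2}$$

*Step 2: two different scales.* Let $A$ consist of the parameters of $\theta$ and $(c_i)_{i\in J'}$. Small disjoint intervals around the other $d+1$ points $r_j$ give mutually $A$-indiscernible subsequences of $(a_i)$. One of them, $I=(a_i)_{i\in J}$ with $r_j\in J$, is indiscernible over $Aw$. It is also indiscernible over $A\cup\{w-a_{r_j}\}$.

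By Lemma 3.2, $w$ absorbs $I$ over $A$. Hence, for $i,p\in J'$, the formula $\theta(x,b_{s,i})$ is constant on $w+a_p+\Gamma(I)$. By (2) and Lemma 4.2, there is a symmetric definable $U\supseteq\Gamma(I)$ with

$$a_p-a_q\notin4dU\qquad\text{for distinct }p,q\in J'.\tag{3}$$

*Step 3: a chain of subgroups.* Suppose $G$ has no Euclidean section. Lemma 4.1 gives a definable $H\le\langle U\rangle$ such that finitely many cosets of $H$ cover $U$. So some coset of $H$ contains $a_i$ for infinitely many $i\in J$.

By saturation, $H\subseteq jU$ for some $j$. By Theorem A, finitely many translates of $2dU$ cover $H$. So, by (3), our coset omits $a_p$ for some $p\in J'$.

Reversing the index order if necessary, assume $J<J'$. By indiscernibility, for each $n$ there is an automorphic image $H_n$ of $H$ such that $a_0,\dots,a_n$ lie in one coset of $H_n$ and $a_{n+1}$ lies outside that coset. The groups $\bigcap_{n\le j\le N}H_j$, for $n\le N$, therefore form a strictly increasing chain. By Baldwin–Saxl they belong to one definable family, independent of $N$. Saturation gives an infinite chain. ∎

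## 5. Dp-minimal groups

In Sections 5 and 6, $G$ is dp-minimal, so we take $d=1$. For definable sets, write $X\lesssim Y$ if finitely many translates of $Y-Y$ cover $X$.

**Lemma 5.1.** *The relation $\lesssim$ is a total preorder.*

*Proof.* Transitivity follows from Theorem A. Suppose $X$ and $Y$ are incomparable. Then there are infinite sequences $x_i\in X$ and $y_j\in Y$ such that the sets $x_i+Y$ are pairwise disjoint, and so are the sets $y_j+X$. But $x_i+y_j$ lies in both $x_i+Y$ and $y_j+X$. This contradicts (F3). ∎

For definable subgroups, put

$$H\preceq H'\iff[H:H\cap H']\le[H':H\cap H'].$$

By Lemma 5.1, at least one of these two indices is finite. By saturation, the smaller one is bounded in any definable family, so $\preceq$ is definable on the family. It is a total preorder: commensurability classes are linearly ordered, and within a class the ratio of the two indices is multiplicative.

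**Lemma 5.2.** *If a definable family of subgroups contains arbitrarily long chains, then $G$ has a valuation definable without parameters.*

*Proof.* Enlarge the family to the family $\mathcal H$ of all subgroups defined by instances of one formula. The groups

$$B_H=\bigcap\{H'\in\mathcal H:H\preceq H'\}\qquad(H\in\mathcal H)$$

form a $\emptyset$-definable chain. By Baldwin–Saxl, the indices $[H:B_H]$ are uniformly bounded. Since $\mathcal H$ contains arbitrarily long chains, there are infinitely many distinct $B_H$. ∎

Write $D_X(t)=X\triangle(X+t)$. The following lemma is a variant of the "finitely many germs" argument of [JSW].

**Lemma 5.3.** *For definable $X,U\subseteq G$ there is $N$, depending only on their defining formulas, with the following property. If $\Gamma\subseteq U$ is any subgroup and $x_1+U,\dots,x_N+U$ are pairwise disjoint, then some $X\cap(x_j+\Gamma)$ is invariant under $N!\cdot\Gamma$. In particular, $D_X(N!\gamma)\lesssim U$ for all $\gamma\in\Gamma$.*

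*Proof.* Suppose the property fails for $N=r^2$. Then the stabilizer in $\Gamma$ of each $X\cap(x_j+\Gamma)$ has index greater than $r^2$. By (F5), we can successively choose $u_1,\dots,u_r\in\Gamma$ that are pairwise incongruent modulo each of the first $r$ stabilizers. Then $(X+u_i)\triangle(X+u_{i'})$ meets $x_j+U$ for all $i\ne i'$ and $j\le r$.

Suppose this happens for every $r$. Compactness and Ramsey's theorem give instances $X,U$ and infinite sequences with the same properties, where $(u_i)$ is indiscernible over the parameters of $X$. By (F2), the sets $(X+u_{2i})\triangle(X+u_{2i+1})$ are $k$-inconsistent for some $k$. Together with the disjoint sets $x_j+U$, they contradict (F3). ∎

**Proposition 5.4.** *Let $\pi:W\to\mathbb R^n$ be a Euclidean section with kernel $L$. Then $n=1$, and:*

1. *for every definable $X\subseteq W$, the set $\pi(X)$ is a finite union of points and intervals;*
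2. *for every definable $X\subseteq G$ there is $m\ge1$ such that $X\cap(x+L)$ is invariant under $m\cdot L$ for all but finitely many cosets $x+L$.*

*Proof.* Choose a countable set $A$ over which properness is witnessed. This is possible because it suffices to treat finite unions of rational balls. Fix an $A$-definable $Z\subseteq W$ containing the preimage of the closed unit ball.

*Step 1. Let $\Omega\le W$ be countable, and let $I$ be an $A\Omega$-indiscernible sequence in $Z$, indexed by $\mathbb Q$. Then there is a definable $U\supseteq\Gamma(I)$ such that $Y\not\lesssim U$ for every definable $Y$ with $\pi(Y\cap\Omega)$ infinite.*

By Proposition 3.3, some $y\in Z$ absorbs $I$ over $A\Omega$. For $g\in\Omega$, the coset $y+g+\Gamma(I)$ is then contained in $Z$ or disjoint from it. If $h\in\Omega\setminus L$, then there is $j$ with $y+jh\in Z$ and $y+(j+1)h\notin Z$, because $\pi(Z)$ is bounded. Lemma 4.2 therefore gives a symmetric definable $U\supseteq\Gamma(I)$ with $4U\cap\Omega\subseteq L$. Thus $\pi$ is constant on the intersection of $\Omega$ with any translate of $U-U$, which proves the claim.

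*Step 2. If $Y\subseteq W$ is definable and $\pi(Y)$ is infinite, then $Z\lesssim Y$.*

Suppose not. By Theorem A, finitely many translates of $2Y-2Y$ do not cover $Z$. Choose a countable $\Omega$ with $\pi(Y\cap\Omega)$ infinite. Choose $I$ as in Step 1 with all differences of distinct terms outside $2Y-2Y$. The resulting $U$ satisfies $U\not\lesssim Y$ and $Y\not\lesssim U$. This contradicts Lemma 5.1.

*Step 3. Fix a unit vector $\mathbf e$. For every definable $X\subseteq W$ there is a finite $B\subseteq\mathbb R^n$ with the following property. For each $\varepsilon>0$ there is $t\in W$ such that $\pi(t)=\delta\mathbf e$ with $0<\delta<\varepsilon$, and $\pi(D_X(t))$ lies within $\varepsilon$ of $B$.*

Choose $v_j\in Z$ with $\pi(v_j)=\mathbf e/j$, and let $\Omega$ be the group they generate. Extract from $(v_j)$ a sequence $I=(u_i)$ that is indiscernible over $A\Omega$ and the parameters of $X$. Take $U$ from Step 1, so that $Z\not\lesssim U$. By Lemma 5.3, $D_X(m(u_0-u_1))\lesssim U$ for some $m\ge1$. By Step 2, the set $B=\pi(D_X(m(u_0-u_1)))$ is finite.

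Indiscernibility over $A$ gives $\pi(u_0)=\pi(u_1)$. By properness, $(u_0,u_1)$ satisfies a formula in $(x,x')$, over $A$ and the parameters of $X$, which implies that $|\pi(m(x-x'))|<\varepsilon$ and that $\pi(D_X(m(x-x')))$ lies within $\varepsilon$ of $B$. Some pair $(v_i,v_j)$ with $i<j$ satisfies the same formula. Take $t=m(v_i-v_j)$.

*Step 4: $n=1$, and (1) holds.* Suppose $n>1$, and apply Step 3 to $Z$. Choose a line parallel to $\mathbf e$ that meets the unit ball and misses $B$. Take $\varepsilon$ smaller than the distance from this line to $B$. Some progression $x+\mathbb Zt$ over the line meets both $Z$ and its complement. It therefore meets $D_Z(t)$, a contradiction.

Now apply Step 3 to an arbitrary $X$. Suppose that $[a,b]$ misses $B$ and contains $\pi(x)$ for some $x\in X$. For small $\varepsilon$, all the points of $x+\mathbb Zt$ over $[a,b]$ lie in $X$. So the closed set $\pi(X)$ contains $[a,b]$. This proves (1).

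*Step 5: (2) holds.* We first construct uniformly definable sets that shrink to $L$. Apply Step 3 to $Z$. For $\beta\in B$, fix a definable $V_\beta\subseteq W$ that contains the preimage of a neighbourhood of $\beta$ and satisfies $\pi(V_\beta)\cap B=\{\beta\}$.

Given $\varepsilon$, take a multiple $s$ of $t$ with $\varepsilon\le\pi(s)\le2\varepsilon$. Since $D_Z(jt)\subseteq\bigcup_{0\le i<j}(D_Z(t)+it)$, the set $\pi(D_Z(s))$ lies within $3\varepsilon$ of $B$. Choose integers $k_\beta$ with $|\beta-k_\beta\pi(s)|\le\varepsilon$, and put

$$U_\varepsilon=\bigcup_{\beta\in B}\ \bigcup_{|i|\le4}\big((D_Z(s)\cap V_\beta)-(k_\beta+i)s\big).$$

These sets are uniformly definable, with the elements $s$ and $k_\beta s$ as parameters.

If $x\in L$, then some $x+js$ lies in $D_Z(s)$. So $|j\pi(s)-\beta|\le3\varepsilon$ for some $\beta\in B$, and hence $|j-k_\beta|\le4$. It follows that for small $\varepsilon$,

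$$L\subseteq U_\varepsilon\subseteq\pi^{-1}[-12\varepsilon,12\varepsilon].$$

Representatives of finitely many distinct cosets of $L$ therefore give disjoint translates of $U_\varepsilon$ once $\varepsilon$ is small. Now (2) follows from Lemma 5.3 with $\Gamma=L$, because $N$ does not depend on $\varepsilon$. ∎

## 6. Proof of Theorem C

A Euclidean section orders $W/L$, but $L$ is only type-definable. We must obtain an order modulo a definable subgroup.

Let $\pi:W\to\mathbb R$ be a Euclidean section with kernel $L$. A subset of $W$ is *locally definable* if it meets every definable subset of $W$ in a definable set. Such a set is definable as soon as its image is bounded. A *half-line* is a locally definable set $P$ with

$$\pi^{-1}(0,\infty)\subseteq P\subseteq\pi^{-1}[0,\infty).$$

**Lemma 6.1.** *Let $Q\subseteq W$ be locally definable. Suppose there are nonempty bounded open intervals $I_0<I_1$ such that $Q$ misses $\pi^{-1}(I_0)$ and contains $\pi^{-1}(I_1)$. Then there are $a\in W$, $m\ge1$ and a half-line $P$ with*

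$$P\cap L=\{x\in L:a+mx\in Q\}.$$

*In particular, half-lines exist.*

*Proof.* After truncating $Q$ outside a large interval, we may assume that it is definable. Take $m$ from Proposition 5.4(2), and put $Q'=\{x\in W:mx\in Q\}$. This set is definable. All but finitely many fibres of $\pi$ are contained in $Q'$ or disjoint from it.

Let $c$ be the left endpoint of the component of $\pi(Q')$ that contains $I_1/m$. By Proposition 5.4(1), $Q'$ misses all fibres just to the left of $c$ and contains all fibres just to the right. Choose $a'$ with $\pi(a')=c$. Take $a=ma'$ and

$$P=\pi^{-1}(0,\infty)\cup\big((Q'-a')\cap L\big).$$

This set agrees with $Q'-a'$ over a neighbourhood of $0$, so it is locally definable. For the last assertion, apply the lemma to a definable subset of $W$ containing $\pi^{-1}[-1,1]$. ∎

For a half-line $P$, put

$$S=\{t\in W:P+t\subseteq P\},\qquad F=W\setminus(S\cup-S).$$

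To decide whether $t\in S$, it suffices to test the elements of $P$ in a fixed definable set containing $\pi^{-1}[0,1]$. So $S$ is locally definable. It is a monoid and a half-line. The set $F$ is a definable subset of $L$, and $F=-F$.

Call $P$ *sharp* if $F$ is covered by finitely many cosets of a definable subgroup contained in $L$.

**Lemma 6.2.** *A sharp half-line yields a local order.*

*Proof.* Suppose $k$ cosets of the definable subgroup $H\le L$ cover $F$. Then $S'=S+H$ is a monoid and a half-line. For $t\in W$, either one of $t,2t,\dots,(k+1)t$ lies outside $F$, or two of them are congruent modulo $H$. In both cases $(k+1)!\,t\in S'\cup-S'$.

So $C=\{t\in W:(k+1)!\,t\in S'\}$ is a monoid and a half-line with $C\cup-C=W$. The subgroup $H_1=C\cap-C\subseteq L$ is definable, and $C$ orders $W/H_1$. Each interval $(a+C)\cap(b-C)$ is definable, together with its order. It is infinite modulo $H_1$ when $\pi(a)<\pi(b)$. ∎

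For $t\in L$, the sets $D_P(t)$ are uniformly definable subsets of $L$. Put $E_P(t)=D_P(t)-D_P(t)$.

**Lemma 6.3.** *Suppose $P$ is not sharp. Then there are a Euclidean section $\rho:W'\to\mathbb R$ with $W'\subseteq L$ and kernel $L'$, a half-line $P'\subseteq W'$, and $m\ge1$ such that:*

- *(a) $m\cdot E_{P'}(t)\subseteq E_P(mt)$ for all $t\in L'$;*
- *(b) if $t\in L'$ lies in no definable subgroup contained in $L'$, then $E_P(t)$ meets $W'\setminus L'$;*
- *(c) if $H\le L$ is definable, then $H\cap W'$ is definable and contained in $L'$.*

*Proof.* **The section.** The set $F$ is nonempty. Let $W'=\langle F\rangle$, and take $\sigma:W'\to\mathbb R^n\times\mathbb Z^k$ from Lemma 4.1. Since $P$ is not sharp, $n\ge1$.

Choose $u\in W'$ with $\sigma(u)\in\mathbb R^n$ so large that $u\notin F$ and $(u+F)\cap F=\emptyset$. Changing sign if necessary, assume $u\in S$. For $x\in F$ we have $u+x\in S$, since otherwise $-x=-(u+x)+u\in S$. So, in the preorder with positive cone $S$, every element of $W'$ lies between two multiples of $u$.

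No negative multiple of $u$ lies in $S$. Indeed, this would give $-u\in S$, and then $F\subseteq S$. It follows that

$$p(x)=\inf\{i/j:\ i\in\mathbb Z,\ j\ge1,\ iu-jx\in S\}$$

is a real-valued sublinear function on $W'$ with $p(\pm u)=\pm1$. The Hahn–Banach theorem gives a homomorphism $\rho:W'\to\mathbb R$ with $\rho\le p$. Then $\rho(u)=1$, $\rho\ge0$ on $S\cap W'$, and $|\rho|\le1$ on $F$.

By saturation, $\rho$ is bounded on every definable subset of $W'$. It therefore vanishes on $\ker\sigma$, and $\rho=\lambda\circ\sigma$ for a linear form $\lambda$ that is nonzero on $\mathbb R^n$.

Since $F=-F$ generates $W'$, there is $v\in F$ with $\rho(v)>0$. Suppose $n+k>1$. Then the level sets of $\lambda$ in $\mathbb R^n\times\mathbb Z^k$ are unbounded. So we can choose $y\in W'$ with $\rho(y)=\rho(v)/2$ and $y,v-y\notin F$. Both $y$ and $v-y$ have positive image under $\rho$, so both lie in $S$. Hence $v\in S$, a contradiction.

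Thus $n=1$ and $k=0$, so $\rho$ is a Euclidean section. Also $S\supseteq\rho^{-1}(1,\infty)$.

**Proof of (a).** As $v\notin S$, there is $a\in P$ with $a+v\notin P$. Necessarily $a\in L$. The set

$$Q=\{x\in W':a+x\in P\}$$

is the intersection of $W'$ with a definable set. It contains $0$, omits $v$, and is closed under adding elements of $\rho^{-1}(1,\infty)$. Hence

$$\alpha=\inf\rho(Q),\qquad\beta=\sup\rho(W'\setminus Q)$$

are finite, and $\alpha\le0<\rho(v)\le\beta$.

Lemma 6.1 gives $a'$, $m$ and a half-line $P'$ with $P'\cap L'=\{x\in L':a+a'+mx\in P\}$. For $t\in L'$, the map $x\mapsto a+a'+mx$ sends $D_{P'}(t)$ into $D_P(mt)$. This proves (a).

**Proof of (b).** By Proposition 5.4(2), there is $l\ge1$ such that $l\cdot L'$ stabilizes all but finitely many of the fibres $Q\cap\rho^{-1}(c)$. For $c\in\{\alpha,\beta\}$, consider the group

$$H_c=\{s\in L':ls\text{ stabilizes }Q\cap\rho^{-1}(c)\}.$$

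We show that $H_c$ is definable. Choose $\varepsilon>0$ such that no exceptional fibre, except possibly the one over $c$, lies within $3\varepsilon$ of $c$. Choose definable sets $V,T$ with

$$\rho^{-1}[c-2\varepsilon,c+2\varepsilon]\subseteq V\subseteq\rho^{-1}(c-3\varepsilon,c+3\varepsilon),\qquad L'\subseteq T\subseteq\rho^{-1}(-\varepsilon/l,\varepsilon/l).$$

If $s\in T\setminus L'$, then $D_Q(ls)$ meets $V$. To see this for $c=\alpha$, take $x\in Q$ with $\rho(x)<\alpha+|\rho(ls)|$. One of $x\pm ls$ has image below $\alpha$, so it lies outside $Q$. Thus $x$ or $x+ls$ belongs to $D_Q(ls)\cap V$. The case $c=\beta$ is symmetric. It follows that

$$H_c=\{s\in T:D_Q(ls)\cap V=\emptyset\},$$

which is definable.

An element $t$ as in (b) lies in neither $H_\alpha$ nor $H_\beta$, so it stabilizes neither fibre. Thus $D_Q(t)\subseteq D_P(t)-a$ has points over both $\alpha$ and $\beta$. Their difference lies in $E_P(t)\cap(W'\setminus L')$.

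**Proof of (c).** Since $P$ is not sharp, $F\not\lesssim H$. So $H\lesssim F$ by Lemma 5.1. Then $\rho(H\cap W')$ is a bounded subgroup of $\mathbb R$, and hence is zero. Therefore $H\cap W'=H\cap T$, which is definable. ∎

**Proof of Theorem C.** By Theorem B and Lemma 5.2, we may assume that $G$ has a Euclidean section. Suppose that $G$ has no local order. Then no half-line in any section is sharp.

Start with any half-line $P_0\subseteq W_0$ and iterate Lemma 6.3. We obtain sections with domains and kernels

$$W_0\supset L_0\supseteq W_1\supset L_1\supseteq\cdots,$$

together with half-lines $P_k$ and integers $m_k$.

By Theorem A there is $K$ such that, for every $t\in L_0$, the set $2E_{P_0}(t)$ is covered by $K$ translates of $E_{P_0}(t)$. Fix $n>K$.

Apply Proposition 5.4(2) to the section $W_n$ and a definable set that agrees with $P_0$ on $L_0$. This gives $l\ge1$ such that, for $t\in l\cdot L_n$, the set $D_{P_0}(t)$ meets only finitely many cosets of $L_n$.

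Choose $s\in W_{n+1}\setminus L_{n+1}$. By repeated use of (c), no nonzero multiple of $s$ lies in a definable subgroup contained in $L_0$. For $k<n$ put

$$t_k=l\,m_k\cdots m_{n-1}\,s,$$

and let $E=E_{P_0}(t_0)$. By (b), $E_{P_k}(t_k)$ meets $W_{k+1}\setminus L_{k+1}$. By (a), its dilate by $m_0\cdots m_{k-1}$ lies in $E$. So $E$ contains elements $\delta_k\in W_k\setminus L_k$ for $1\le k\le n$. These elements are $\mathbb Z$-linearly independent modulo $L_n$.

The image $\bar E$ of $E$ in $G/L_n$ is finite and contains $0$. Independence of the $\delta_k$ gives $|j\bar E|\ge(j/n)^n$ for all $j\ge1$. On the other hand, $2E\subseteq T+E$ for some $T$ with $|T|\le K$. So $jE\subseteq(j-1)T+E$, and $|j\bar E|\le j^K|\bar E|$. Since $n>K$, these two bounds are incompatible for large $j$. ∎

## 7. Proof of Theorem D

### 7.1. The integers

Let $\mathcal Z$ be a proper dp-minimal expansion of $(\mathbb Z,+)$, with monster model $G$. We use two known results.

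- $\mathcal Z$ is unstable [CP].
- If $\mathcal Z$ defines $\mathbb N$, or does not eliminate $\exists^\infty$, then it is interdefinable with $(\mathbb Z,+,<)$ [A1].

The three alternatives exclude one another. They respectively provide arbitrarily large uniformly definable families of disjoint long intervals, disjoint arcs, and disjoint cosets. By Kronecker's theorem, families of any two of these kinds can be chosen so that every member of one meets every member of the other. By compactness, this contradicts (F3).

Assume that the first and third alternatives fail. A valuation on $G$ definable without parameters would give an infinite definable chain of subgroups of $\mathbb Z$, and so a generalized valuation. By Lemma 5.2, chains in each definable family of subgroups therefore have bounded length.

An infinite definable family of subgroups of $\mathbb Z$ would give arbitrarily long chains of finite intersections, and these are uniformly definable by Baldwin–Saxl. So every such family is finite. Consequently, the definable subgroups of $G$ are $\{0\}$ and the groups $m\cdot G$.

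By Theorem C, $G$ has a local order. Its subgroup $H$ has infinite index, so $H=\{0\}$. Take an infinite interval $J=[0,a)$, with its order $\prec$. The triple $(J,\prec,a)$ has the following properties.

- $\prec$ is a linear order on $J$ with least element $0$.
- For $x,y\in J$ there is a unique $\epsilon=\epsilon(x,y)\in\{0,1\}$ with $x+y-\epsilon a\in J$.
- The lexicographically ordered set $\Lambda=\mathbb Z\times J$ is an ordered abelian group under $(k,x)+(l,y)=(k+l+\epsilon,\ x+y-\epsilon a)$.

These are first-order conditions on $(J,\prec,a)$, since the ordered group axioms involve only bounded carries. As $\exists^\infty$ is eliminated, there is such a triple definable in $\mathcal Z$ itself, with $J$ infinite. We work with this triple.

Put $u=(1,0)\in\Lambda$. Its multiples are cofinal in $\Lambda$. The homomorphism $f(k,x)=ka+x$ maps $[0,u)$ bijectively onto $J$. It maps $[-u,0)$ onto $J-a$, which is disjoint from $J$ by the uniqueness of $\epsilon(x,0)$.

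Suppose $\Lambda$ is not archimedean. Then some $\lambda>0$ has all its multiples below $u$. For $c=f(\lambda)\ne0$ we get $\{x:cx\in J\}=\mathbb N$, contrary to our assumption.

So $\Lambda$ embeds in $\mathbb R$. It is dense, because $[0,u)$ is infinite. The kernel of $f$ is discrete, and it is nonzero because $\Lambda$ is not cyclic. Rescale so that $\ker f=\mathbb Z$; then $u\le1$. Choose $\alpha\in\Lambda$ such that $c=f(\alpha)$ generates $f(\Lambda)$. Then $\Lambda=\mathbb Z+\mathbb Z\alpha$, and $\alpha$ is irrational.

Write $\{r\}$ for the fractional part of $r$. We have $cx\in J$ exactly when $\{x\alpha\}<u$. For such $x$ and $y$, we have $cx\prec cy$ exactly when $\{x\alpha\}<\{y\alpha\}$. Thus one arc is definable together with its order. Since $u\in\mathbb Z+\mathbb Z\alpha$, its translates by multiples of $u$ are definable as well, and finitely many of them cover the circle. Concatenating them defines the relation $\{x\alpha\}<\{y\alpha\}$ on all of $\mathbb Z$. Hence $C_\alpha$ is definable. ∎

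### 7.2. Fields

Let $K$ be a dp-minimal expansion of an infinite field that is not strongly minimal. The conclusion is preserved under elementary equivalence, so we take $K$ to be a monster model.

By [J1], $K$ has a definable nondiscrete Hausdorff field topology, so it is unstable. By [J2] (see [SW, §5.7]), if $K$ is not algebraically closed, then it defines a field order or a nontrivial valuation. So assume that $K$ is algebraically closed.

*The additive group has no Euclidean section.* Suppose $\pi:W\to\mathbb R$ is one. Take a symmetric definable $Z\subseteq W$ with $\pi(Z)$ infinite, and take $i\in K$ with $i^2=-1$. Multiplication by $i$ preserves $\lesssim$ and exchanges $Z$ and $iZ$. By Lemma 5.1, $X=Z\cup iZ\lesssim Z$.

Take $\sigma:\langle X\rangle\to\mathbb R^n\times\mathbb Z^k$ from Lemma 4.1. If $n=0$, then $H=\ker\sigma$ is definable and $Z\lesssim H\lesssim Z$. The second relation forces $\pi(H\cap W)=0$. The first then makes $\pi(Z)$ finite, a contradiction. So $n=1$ by Proposition 5.4.

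The kernel of $\sigma$ consists of those $x$ for which $\mathbb Zx$ lies in a definable subset of $\langle X\rangle$. It is therefore invariant under multiplication by $i$. The induced automorphism of $\mathbb R\times\mathbb Z^k$ preserves bounded sets and the divisible part $\mathbb R$. So it acts on $\mathbb R$ as a real scalar with square $-1$, which is impossible.

*The valuation.* By Theorem B and saturation, $K$ has an infinite proper definable additive subgroup $H$. Put

$$\mathcal O=\{a\in K:aH\preceq H\}.$$

This set is definable and closed under multiplication. It contains $a$ or $a^{-1}$ for every $a\ne0$.

The indices $[H:H\cap a^{-1}H]$ are bounded as $a$ ranges over $\mathcal O\setminus\{0\}$. By Baldwin–Saxl, $H'=\{x:\mathcal Ox\subseteq H\}$ has finite index in $H$. Clearly $\mathcal OH'\subseteq H'$. Conversely, if $a\ne0$ and $aH'\subseteq H'$, then $aH\preceq H$, because $[aH:aH']=[H:H']$.

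Thus $\mathcal O=\{a:aH'\subseteq H'\}$ is a ring, and hence a valuation ring. It is not all of $K$, since $0\ne H'\ne K$. ∎

### 7.3. P-minimality

Let $K$ be a monster model of a dp-minimal expansion of a finite extension of $\mathbb Q_p$. Let $v$ be the normalized valuation, $\mathcal O$ the valuation ring, $\mathfrak m$ its maximal ideal, and $q$ the size of the residue field. We must show that every definable $X\subseteq K$ is definable in the field language.

Every nonempty bounded definable subset of the value group $vK$ has a maximum, because this holds in the standard model. So the full structure induced on $vK$ is dp-minimal and has no nontrivial definable convex subgroup. By [SW, §5.6], all its definable relations are Presburger definable.

A *ball of level $\gamma$* is a set $B(x,\gamma)=\{y:v(y-x)\ge\gamma\}$. Call a ball *mixed* if it meets both $X$ and its complement. The *distance* between two disjoint balls is the common valuation of the differences between their points.

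Apply Lemma 5.3 with $\Gamma=U=B(0,\gamma)$. It shows that the mixed balls of level $\gamma+v(N!)$ lie in fewer than $N$ balls of level $\gamma$. So at each level there are at most $w=Nq^{v(N!)}$ mixed balls.

Let $R(\gamma,\delta)$ say that $\gamma<\delta$ and that two mixed balls of level $\delta$ have distance $\gamma$. This implies $R(\gamma,\delta')$ whenever $\gamma<\delta'\le\delta$. Put $R_k=\{\gamma:R(\gamma,\gamma+k)\}$. By Presburger quantifier elimination there is $s\ge1$, independent of $k$, such that each $R_k$ is a finite union of intersections of intervals with cosets of $s\cdot vK$.

Take $k=sw$. We claim that $R_k$ is finite. Otherwise it contains a progression $\gamma,\gamma+s,\dots,\gamma+(w-1)s$. All $w$ of these values are then distances between mixed balls of level $\gamma+k$. But at most $w$ points of an ultrametric space determine at most $w-1$ distances. This proves the claim.

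Let $\mathcal T$ be the family of balls that contain a mixed ball $k$ levels deeper. The distance between two disjoint members of $\mathcal T$ lies in $R_k$. So a pairwise disjoint subfamily of $\mathcal T$ has at most $q^{|R_k|}$ members. Choose such a subfamily of maximum size.

Inside each chosen ball, the members of $\mathcal T$ form a definable chain. Every definable chain of balls has a common point, by compactness of balls in the standard model and transfer. Every member of $\mathcal T$ meets a chosen ball, and so contains it or is contained in it. Hence there is a nonempty finite set $C$ that meets every member of $\mathcal T$.

For $c\in C$, let $V_c$ be the set of $x\notin C$ such that $v(x-c)\ge v(x-c')$ for all $c'\in C$. If $x\in V_c$ and $\gamma=v(x-c)$, then $B(x,\gamma+1)$ misses $C$. So $B(x,\gamma+k+1)$ is not mixed. Hence

$$Y_c=(X\cap V_c)-c$$

is invariant under multiplication by $1+\mathfrak m^{k+1}$.

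Let $n=|(\mathcal O/\mathfrak m^{k+1})^\times|$. Two elements with the same valuation in the same coset of $(K^\times)^n$ have ratio in $1+\mathfrak m^{k+1}$. So on each of the finitely many cosets of $(K^\times)^n$, membership in $Y_c$ is a Presburger condition on the valuation. Therefore each $Y_c$ is definable in the field language. The sets $V_c$ cover $K\setminus C$, so $X$ is definable in the field language too. ∎
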